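# The indecomposable modular representations of the quaternion groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the finite-dimensional indecomposable representations of the generalised quaternion group of order $2n$ in characteristic two. The non-projective ones fall into families indexed by the primitive closed geodesics of the hyperbolic sphere with cone points of orders $3,3,n$. Each module is given by explicit generators and relations.

## 1. Introduction

Bondarenko and Drozd [BD] proved that a finite $p$-group has tame, infinite representation type exactly when $p=2$ and the group is dihedral (including the Klein four-group), semidihedral or generalised quaternion. The indecomposable modules were listed by Bondarenko [Bo] and Ringel [Ri] for dihedral groups. The semidihedral case was treated in [BD] and by Crawley-Boevey [CB].

For a quaternion group, tameness follows from an embedding into a semidihedral group. This shows that each indecomposable is a summand of a restricted module, but it identifies neither the summands nor the isomorphisms between them. It is also known that the stable Auslander–Reiten components are tubes of rank at most two [Er]. To my knowledge no list of the indecomposables has been given, even for $Q_8$. The classification for algebras of quaternion type is recorded as unknown in [BM].

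**What is new.** Theorem 2.2 and Corollary 2.3 give a complete list, without repetitions, for every generalised quaternion group. The field is any field of characteristic two, except that for $Q_8$ it must contain $\mathbb F_4$.

**Method.** The language of trajectories and induction comes from Christ's work on perverse schobers [Ch]. He constructs left and right induction functors by gluing local data along trajectories on a surface. He then shows that an induced object evaluates to a sum of transports, one for each passage of the trajectory, and that the unit of the adjunction splits.

We obtain similar statements on a closed orbifold, with closed geodesics as the trajectories. Here left and right induction turn out to agree, which makes the induced modules split off. Christ's theorems concern surfaces with boundary, so we prove the analogues from scratch.

Several other ideas are borrowed.

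- The use of linear relations along words goes back to Gelfand–Ponomarev and [Ri].
- Encoding the relation for $x^2$ by an idempotent, and comparing the two tails of a word at that idempotent, is Crawley-Boevey's idea [CB].
- The link between quaternion type and triangulations appears in [La, ES].
- Plain and notched ends come from [FST], and our detours resemble those of [LF].

We quote only elementary hyperbolic geometry, the representation theory of extended Dynkin quivers, basic facts on Coxeter galleries, and Ringel's string and band classification. All modules are finite-dimensional.

## 2. The classification

### 2.1. The algebra

Let $k$ be any field and let $n=2m\ge4$. Put $w_x=(yx)^{m-1}y$ and $w_y=(xy)^{m-1}x$, and define
$$\Lambda=k\langle x,y\rangle/(x^2-w_x,\ y^2-w_y,\ \text{all words of length }n).$$
We write $a,b$ for letters in $\{x,y\}$ and $J$ for the radical. Note that $a^2J=Ja^2=0$.

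The following presentation is essentially Dade's [Da]; see also [Be].

**Lemma 2.1.** *Let $Q$ be a generalised quaternion $2$-group of order $2n$ and let $\operatorname{char}k=2$. If $n=4$, assume $\mathbb F_4\subseteq k$. Then $kQ/\operatorname{soc}kQ\cong\Lambda$.*

*Proof.* Choose generators $\mathbf i,\mathbf j$ with $\mathbf i^2=\mathbf j^2=\rho^m$, where $\rho=\mathbf{ij}$ has order $n$. Put $u=\mathbf i+\mathbf j$. Then $u^2=\rho+\rho^{-1}$ is central, $u^n=0$, and $\mathbf iu+u\mathbf i=\mathbf ju+u\mathbf j=u^2$. Repeatedly squaring $\rho^2=u^2\rho+1$ gives
$$1+\rho^m=u^{n-2}\rho+q^2,\qquad q=\sum_{2\le 2^i<m}u^{m-2^i}.$$

Put $p=q+u^{n-3}$ if $n\ge8$. If $n=4$, put $p=\zeta u$, where $\zeta^2+\zeta=1$. Then $x_0=1+\mathbf i+p$ and $y_0=1+\mathbf j+p$ generate the radical $J$ of $kQ$, and
$$x_0^2=y_0^2=u^{n-2}(\rho+1)\equiv(x_0+y_0)^{n-1}\equiv (y_0x_0)^{m-1}y_0+(x_0y_0)^{m-1}x_0\pmod{J^n}.$$
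Hence $x=x_0+(y_0x_0)^{m-1}$ and $y=y_0+(x_0y_0)^{m-1}$ satisfy the relations of $\Lambda$ modulo $J^n$.

Each $J^i/J^{i+1}$ is spanned by alternating words, and $u^n=0$ gives $(xy)^m\equiv(yx)^m$ modulo $J^{n+1}$. So $J^{n+1}=0$ and $\dim J^n\le1$. Since $\dim\Lambda\le 2n-1$, the surjection $\Lambda\to kQ/J^n$ is bijective and $J^n$ is the socle. ∎

### 2.2. Trajectories and induction

Tile the hyperbolic plane $\mathbb H$ by equilateral triangles with angles $\pi/n$. Colour the triangles alternately $x$ and $y$. Let $G$ be the group of symmetries preserving orientation and colours. It is the $(3,3,n)$ triangle group, and it acts simply transitively on edges. Its involutions are the half-turns $\sigma_c$ about the vertices $c$.

The edges at $c$ are its *spokes*. We number them clockwise as $s_i=[c,v_i]$, with $i$ taken modulo $2n$, so that $\sigma_cs_i=s_{i+n}$.

An *axis* is the unoriented axis of a hyperbolic element of $G$. The orbits of axes are the primitive closed geodesics of $\mathbb H/G$. The *walls*, meaning the lines made up of edges, form one orbit of axes. All other axes are called *trajectories*.

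Let $\gamma$ be a trajectory meeting a closed edge $E$. When we *enter a triangle through $E$*, we use the following notation.

- $A$ and $B$ are the left and right endpoints of $E$.
- $C$ is the third vertex of the triangle, and $a$ is its colour.
- $\gamma$ is oriented so that it crosses the wall of $E$ towards the side containing $C$.
- $h=h_\gamma$ is the hyperbolic sine of the signed distance from $\gamma$, positive on the left.

Thus $h(A)\ge0\ge h(B)$, and at most one of $A,B,C$ lies on $\gamma$.

Define a finite quiver $K_\gamma$ as follows. Its vertices, called *positions*, are the $G$-orbits of pairs $(\gamma',E)$ with $\gamma'\in G\gamma$ and $E$ meeting $\gamma'$. Whenever $h(C)\ge0$ there is an arrow
$$(\gamma,AB)\longrightarrow(\gamma,BC)\quad\text{labelled }a .$$
We attach to $\gamma$ a ring $R_\gamma$, and to each $R_\gamma$-module $U$ a representation $\tilde U$ of $K_\gamma$. There are two cases.

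**The trajectory contains no vertex.** Then $K_\gamma$ is an acyclic quiver of type $\tilde A$, recording the edges crossed in one period. Put $R_\gamma=k[t^{\pm1}]$. The representation $\tilde U$ has $U$ at every position, $t$ on one fixed arrow, and the identity on the others.

**The trajectory contains a vertex.** Its stabiliser is generated by the half-turns about two consecutive vertices $c,c'$ on it. The edges $E_0,\dots,E_r$ crossed between $c$ and $c'$ form a zigzag of type $A$. The spokes at $c$ contribute a *cell*, consisting of two paths
$$s_1\to s_2\to\dots\to s_n\ \ (\text{labelled }w_a),\qquad s_1\xrightarrow{a}E_0\xrightarrow{a}s_n .$$
Here $a$ is the colour of the triangle spanned by $c$ and $E_0$. There is a similar cell at $E_r$.

Put $R_\gamma=k\langle e,f\rangle/(e^2-e,\ f^2-f)$. The representation $\tilde U$ has $U$ along the zigzag, $eU$ at the spokes of $c$, and $fU$ at the spokes of $c'$. The arrows $s_1\to E_0\to s_n$ are the inclusion and the projection $eU\to U\to eU$, and likewise for $f$. All other arrows are identities.

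In both cases $U\mapsto\tilde U$ is fully faithful.

For a $\Lambda$-module $M$, let $\operatorname{res}_\gamma M$ be the representation with $M$ at every position and each arrow acting by its label. Let $\operatorname{ind}^L_\gamma$ and $\operatorname{ind}^R_\gamma$ be the left and right adjoints of $\operatorname{res}_\gamma$. We define
$$M(\gamma,U)=\operatorname{ind}^L_\gamma\tilde U=\Big(\bigoplus_j\Lambda\otimes\tilde U_j\Big)\Big/\big\langle\, a\otimes u-1\otimes\tilde U_\xi u\,\big\rangle ,$$
with one relation for each arrow $\xi$, of label $a$, and each vector $u$ at its source.

### 2.3. Wall modules

Put $X=(xy)^{m-1}$ and $Y=(yx)^{m-1}$. Then $x^2=yX=Yy$, $\ y^2=xY=Xx$ and $XY=YX=0$.

Let $V=(\alpha\colon V_1\to V_2,\ \beta\colon V_2\to V_1)$ be an indecomposable representation of the oriented two-cycle. Write $\Theta_r$ for the one with $V_1=V_2=k[\theta]/(\theta^r)$, $\alpha=1$ and $\beta=1+\theta$.

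A *wall datum* is a triple $(V;\varepsilon,\varepsilon')$ with $\varepsilon,\varepsilon'\in\{0,1\}$. We require $\varepsilon=\varepsilon'=0$ unless $V$ is some $\Theta_r$, and we exclude $(\Theta_1;1,1)$.

The module $W(V;\varepsilon,\varepsilon')$ is generated by the images of linear maps $g_1,g_2$ defined on $V_1,V_2$, subject to
$$xg_1=Yg_2\alpha,\qquad yg_2=Xg_1\beta. \tag{1}$$
If $\varepsilon'=0$ we also impose $x^2g_1=0$. If $\varepsilon=1$ we adjoin a generator $g_0$ with $xg_0=g_1(\theta^{r-1})$ and $yg_0=g_2(\theta^{r-1})$.

### 2.4. The result

**Theorem 2.2.** *The following $\Lambda$-modules are indecomposable and pairwise non-isomorphic, and every indecomposable $\Lambda$-module is isomorphic to one of them.*

1. *The modules $M(\gamma,U)$, where $\gamma$ runs through the $G$-orbits of trajectories and $U$ through the indecomposable $R_\gamma$-modules. The dimension is $\dim\tilde U=\sum_j\dim\tilde U_j$.*
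2. *The modules $W(V;\varepsilon,\varepsilon')$, one for each wall datum. The dimension is $(n-1)(\dim V_1+\dim V_2)+\varepsilon+\varepsilon'$.*

A non-projective indecomposable $kQ$-module is annihilated by the socle, so Lemma 2.1 gives:

**Corollary 2.3.** *For $Q$ and $k$ as in Lemma 2.1, the indecomposable $kQ$-modules are $kQ$ itself and the modules of Theorem 2.2.*

The coefficient modules are classical. Over an algebraically closed field, those for $k[t^{\pm1}]$ are the invertible Jordan blocks. Those for two idempotents are
$$e=\begin{pmatrix}I&I\\0&0\end{pmatrix},\qquad f=\begin{pmatrix}0&0\\ L&I\end{pmatrix},$$
with $L$ a Jordan block of eigenvalue different from $0$ and $1$, together with four uniserial modules in each dimension.

**Examples for $Q_8$.** The line containing an altitude has $r=0$, and its four one-dimensional coefficient modules give modules of dimensions $1,5,5,9$. The line through the midpoints of two sides of a triangle gives the modules with $J^2M=0$ for which $x$ and $y$ both map $M/JM$ isomorphically onto $JM$. Finally, $W(\Theta_1;1,0)=kQ/\operatorname{soc}kQ$.

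## 3. Preliminaries

### 3.1. Geometry

We use the hyperboloid model $\langle P,P\rangle=-1$. An oriented unit-speed line $\gamma$ has a left unit normal $\nu_\gamma$, and $h_\gamma=\langle\nu_\gamma,\cdot\rangle$ is linear. We normalise the determinant by $\det(\gamma,\dot\gamma,\nu_\gamma)=1$. We have
$$P+\sigma_cP=2\cosh d(c,P)\,c,\qquad C+C'=\vartheta\,(A+B), \tag{2}$$
where $ABC$ and $ABC'$ are adjacent triangles and $\vartheta>0$ is a constant.

Distinct axes in a discrete group have no common endpoint at infinity. So only finitely many edges meet two given distinct axes.

A *triple* $(\gamma,\delta,E)$ consists of two trajectories meeting $E$. Orient them to cross the wall of $E$ in the same direction, and put $\kappa=\langle\nu_\gamma,\nu_\delta\rangle$. Then $\kappa<1$ if they cross, $\kappa=1$ if they are equal, and $\kappa>1$ if they are disjoint. In the last case their left half-planes are nested.

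Let $\delta^c$ be the line $\sigma_c\delta$, oriented so that $h_{\delta^c}=-h_\delta\circ\sigma_c$. Then
$$\nu_{\delta^c}=\nu_\delta+2h_\delta(c)\,c,\qquad \langle\nu_\gamma,\nu_{\delta^c}\rangle=\langle\nu_\gamma,\nu_\delta\rangle+2h_\gamma(c)h_\delta(c). \tag{3}$$

Write $p_E$ for the midpoint of $E$. Write $t_\gamma(P)$ for the parameter of the foot of the perpendicular from $P$ to $\gamma$.

**Lemma 3.1.**

(a) *Enter $ABC$ through $E$. Put $E'=BC$ if $h_\gamma(C)\ge0$, and $E'=AC$ otherwise. Then $t_\gamma(p_E)<t_\gamma(p_{E'})$ and $t_\gamma(p_E)<t_\gamma(C)$.*

(b) *If $h_\gamma(c)<0$ and $\gamma$ meets the spokes $s_i,\dots,s_{i+n-2}$ at $c$, then $t_\gamma(p_{s_i})<t_\gamma(c)<t_\gamma(p_{s_{i+n-2}})$.*

*Proof.* (a) By mirror symmetry assume $h_\gamma(C)\ge0$. The difference $t_\gamma(P')-t_\gamma(P)$ has the sign of $\det(P,P',\nu_\gamma)$, which is linear in $\nu_\gamma$. The signs of $h_\gamma$ at $A,B,C$ make $\nu_\gamma$ a non-negative combination of the normals of the lines $B\to C$, $A\to C$ and $A\to B$. For these three lines the inequalities follow by comparison with the perpendicular bisectors of the sides. The one exception is that $p_E$ and $C$ have the same foot on $AB$, and $\gamma$ is not that line.

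(b) A ray from $c$ meeting $\gamma$ makes an angle less than $\pi/2$ with the perpendicular to $\gamma$. The two extreme spokes make the angle $(n-2)\pi/n\ge\pi/2$. So they lie strictly on opposite sides of that perpendicular. ∎

### 3.2. Sections and duality

A *section* along $\gamma$ is a morphism $z\colon\tilde U\to\operatorname{res}_\gamma M$. A *cosection* is a morphism $\varphi\colon\operatorname{res}_\gamma M\to\tilde U$. We say that $(\gamma,U)$ *occurs in* $M$ if there are $z$ and $\varphi$ with $\varphi z=1$.

Reversing words identifies $\Lambda$ with $\Lambda^{\mathrm{op}}$. Reflection in an altitude preserves colours and reverses all arrows. Passing to $M^*$ and reflecting therefore interchanges sections with cosections, and $\operatorname{ind}^L$ with $\operatorname{ind}^R$. We call this *duality*.

Let $Z(\gamma,E)\subseteq M$ be the image of $z$ at a position. Let $\Phi(\gamma,E)\subseteq M^*$ be the space of functionals factoring through $\varphi$ there. An arrow of $\tilde U$ is a projection if $h(C)=0$, an inclusion if $h(A)=0$, and bijective otherwise. If $h(C)\le0$, there is an arrow from $AC$ to $AB$. Hence
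$$\begin{aligned}
h(C)\ge0&\Rightarrow aZ(\gamma,AB)\subseteq Z(\gamma,BC),&\quad h(C)<0&\Rightarrow Z(\gamma,AB)\subseteq aZ(\gamma,AC),\\
h(C)\le0&\Rightarrow \Phi(\gamma,AB)a\subseteq\Phi(\gamma,AC),&\quad h(C)>0&\Rightarrow\Phi(\gamma,AB)\subseteq\Phi(\gamma,BC)a.
\end{aligned}\tag{4}$$

**Pushing rule.** Suppose $h(c)\le0\le h(v_1)$. Apply to $Z(\gamma,s_1)$ the colours of the successive triangles clockwise around $c$. By (4), the result after $i-1$ letters lies in $Z(\gamma,s_i)$ as long as $h(v_2),\dots,h(v_i)\ge0$. At the first $i$ with $h(v_i)<0$ it lies in $b^2M$, where $b$ is the last letter applied, and any further letter kills it.

### 3.3. Three extended Dynkin quivers

To an axis and a module $M$ we attach a representation of an extended Dynkin quiver, with certain *distinguished maps*.

(i) For a trajectory without vertices, take $\operatorname{res}_\gamma M$. All arrows are distinguished.

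(ii) For a trajectory through vertices, keep the zigzag and replace each cell by the two inclusions $aM\to M\leftarrow\ker a$. This has type $\tilde D$. The zigzag arrows are distinguished, as is the map from the direct sum of the two new spaces at each end.

(iii) For a wall, put $M$ at four vertices, with arrows $X\colon1\to1'$, $Y\colon2\to2'$, $x\colon1\to2'$ and $y\colon2\to1'$. The arrows $X$ and $Y$ are distinguished.

Call a representation of one of these quivers *good* if its distinguished maps are bijective. Good representations correspond to $R_\gamma$-modules in (i) and (ii), and to pairs $(\alpha,\beta)$ in (iii).

We use the following facts from [DR]. An indecomposable is regular exactly when its defect is zero. Regular representations form an exact abelian subcategory, which is a direct sum of tubes, and the indecomposables in it are uniserial. There are no non-zero maps from regular to preprojective, or from preinjective to regular, representations. Also $\operatorname{Ext}^1(\text{regular},\text{preinjective})=0=\operatorname{Ext}^1(\text{preprojective},\text{regular})$.

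**Lemma 3.2.** *If a non-zero morphism between good representations factors through $\mathcal X$, then $\mathcal X$ has a non-zero good summand.*

*Proof.* In each case the defect is a non-zero multiple of $\sum(\dim\text{source}-\dim\text{target})$, summed over the distinguished maps. So good representations are regular, and their regular subobjects and quotients are good. They are also closed under extensions.

We may assume that $\mathcal X$ is indecomposable. It is then regular, hence uniserial. The kernel of the second map does not contain the image of the first, so it is contained in that image. This kernel and the quotient by it are therefore good. ∎

**Lemma 3.3.** *In cases (i) and (ii), a good summand corresponding to $U$ makes $(\gamma,U)$ occur in $M$.*

*Proof.* Case (i) is the definition. In case (ii) we have $z$ and $\varphi$ on the zigzag, and must extend them over the cells.

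Since $z_{E_0}(eU)\subseteq aM$, choose $z_{s_1}$ with $az_{s_1}=z_{E_0}|_{eU}$. Since $e\varphi_{E_0}$ kills $\ker a$, choose $\varphi_{s_n}$ with $\varphi_{s_n}a=e\varphi_{E_0}$. Extend both along the path labelled $w_a$. The remaining equations, including $\varphi z=1$, follow from $w_a=a^2$, $\ az_{E_0}(1-e)=0$ and $(1-e)\varphi_{E_0}a=0$. ∎

## 4. Triangularity

Let $ABC$ and $ABC'$ be the two triangles on $E$. Define the *slope*
$$\lambda(\gamma,E)=\frac{h_\gamma(C)-h_\gamma(C')}{h_\gamma(A)-h_\gamma(B)} .$$
It does not depend on which triangle is entered.

**Proposition 4.1.** *Fix a section along one orbit of trajectories and a cosection along another, possibly the same. If $\gamma\ne\delta$ lie in these orbits, both meet $E$, and $\lambda(\delta,E)\ge\lambda(\gamma,E)$, then $\Phi(\delta,E)\,Z(\gamma,E)=0$.*

*Proof.* For distinct oriented trajectories put
$$\omega(P)=\det(P,\nu_\delta,\nu_\gamma),\qquad \eta(t)=h_\delta(\gamma(t))=\eta_+e^t+\eta_-e^{-t},\quad \eta_\pm\ne0.$$
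Expanding in the frame $\gamma,\dot\gamma,\nu_\gamma$ shows that $\omega(P)$ has the sign of $\eta'(t_\gamma(P))$. The vectors $C-C'$ and $A-B$ form a positive orthogonal basis of the tangent plane at $p_E$. So $\omega(p_E)$ has the sign of $\lambda(\delta,E)-\lambda(\gamma,E)$.

Call a triple *bad* if $\gamma\ne\delta$, $\ \omega(p_E)\ge0$ and $\Phi(\delta,E)Z(\gamma,E)\ne0$. There are finitely many triples modulo $G$. Suppose a bad one exists, and choose it with $\kappa$ minimal. Enter the triangle for which $\gamma\cap E$ lies weakly to the left of $\delta\cap E$.

Then $\eta$ takes a non-negative value. If $\eta_+<0$, this would force $\eta_->0$ and $\eta'<0$ everywhere, contrary to badness. So $\eta_+>0$, and $e^t\eta'(t)$ is strictly increasing. With $E'$ as in Lemma 3.1(a), it follows that
$$\omega(p_{E'})>0\quad\text{and}\quad\omega(C)>0. \tag{5}$$

*Step 1: advance until the trajectories separate.* Rescale $h_\gamma$ and $h_\delta$ so that both take the value $1$ on $A-B$. Let $d$ be the second minus the first. Then $d(A)=d(B)\ge0$ and $d(C)\ge d(C')$. By (2), $d(C)+d(C')\ge0$. Thus $d\ge0$ on the triangle, and $d(C)>0$ because $d\neq0$. There are three possibilities.

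- $h_\gamma(C)\ge0$. Then $h_\delta(C)>0$, and $(\gamma,\delta,BC)$ is bad by (4) and (5).
- $h_\delta(C)\le0$. Then $h_\gamma(C)<0$, and likewise $(\gamma,\delta,AC)$ is bad.
- $h_\gamma(C)<0<h_\delta(C)$.

In the first two cases $\gamma$ is still weakly to the left of $\delta$ on the new edge, and we repeat the step. The edges obtained are distinct by Lemma 3.1(a), and they meet both lines. So we eventually reach the third case.

*Step 2: turn about the separating vertex.* Put $c=C$, $s_0=BC$ and $s_1=AC$. By (4), $\Phi(\delta,s_0)\,a^2\,Z(\gamma,s_1)\ne0$. Equivalently,
$$\Phi(\delta^c,s_n)\,w_a\,Z(\gamma,s_1)\ne0 .$$
The word $w_a$ consists of the colours between $s_1$ and $s_n$. The pushing rule and its dual show that $\gamma$ meets $s_1,\dots,s_{n-1}$, that $\delta^c$ meets $s_2,\dots,s_n$, and that
$$\Phi(\delta^c,s_i)\,Z(\gamma,s_i)\ne0\qquad(2\le i\le n-1).$$

By (3), the triples $(\gamma,\delta^c,s_i)$ have smaller $\kappa$. Also by (3), $\omega(c)$ is unchanged when $\delta$ is replaced by $\delta^c$. It is positive by (5), so $\delta^c\ne\gamma$. Now let $\omega$ and $\eta$ refer to the pair $(\gamma,\delta^c)$.

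If $\eta_+>0$, then Lemma 3.1(b) gives $\omega(p_{s_{n-1}})>0$.

If $\eta_+<0$, then $\omega(c)>0$ forces $\eta_-<0$. So $\gamma$ lies to the right of $\delta^c$, and $\delta^c$ lies to the left of $\gamma$. The function $t\mapsto h_\gamma(\delta^c(t))$ is then positive, hence convex. Its derivative at $t_{\delta^c}(P)$ has the sign of $-\omega(P)$. Lemma 3.1(b) for $\delta^c$ now gives $\omega(p_{s_2})>0$.

In either case we have a bad triple with smaller $\kappa$, a contradiction. ∎

**Corollary 4.2.** *Suppose $(\gamma_1,U_1),\dots,(\gamma_l,U_l)$ occur in $M$ and the $\gamma_i$ lie in different orbits. Then $\dim M\ge\sum_i\dim\tilde U_i$.*

*Proof.* Fix an edge $E$. The positions correspond bijectively to the trajectories in these orbits that meet $E$. Order them by slope. The composite $\bigoplus_{i,j}(\tilde U_i)_j\to M\to\bigoplus_{i,j}(\tilde U_i)_j$ is then block triangular, with identity blocks on the diagonal. ∎

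## 5. The induced modules

A *bottom* is the last position of a path $(\gamma,s_1)\to\dots\to(\gamma,s_n)$ around a vertex $c$. Thus $h(c)\le0\le h(v_1),\dots,h(v_n)$. By (2), $h(v_i)>0$ for $1<i<n$.

Let $j=(\gamma,AB)$ and enter a triangle with $h(C)<0$. Let $c_0=B,\ c_1=C,\ c_2,\dots$ be the consecutive vertices of the wall $BC$. We say that $j$ *has a detour* if, for some $q\ge1$:

- $h(c_1),\dots,h(c_q)<0\le h(c_{q+1})$, and
- $h\ge0$ at all neighbours of $c_1,\dots,c_q$ lying strictly on the same side of the wall as $A$.

In that case $h(B)<0$. Start at $j$, follow the spokes at $c_1,\dots,c_q$ on the side of $A$, and finish at the bottom $j^+=(\gamma,[c_q,c_{q+1}])$. This is a walk in $K_\gamma$ whose backward arrows are bijective. It therefore defines a transport $\tau_j\colon\tilde U_j\to\tilde U_{j^+}$.

**Proposition 5.1.** *As a vector space, $M(\gamma,U)=\bigoplus_j\tilde U_j$. A letter $a$ acts on $\tilde U_j$ by the arrow if $h(C)\ge0$, by $\tau_j$ if there is a detour, and by zero otherwise.*

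*Proof.* First we show that every section obeys these formulas. Let $h(C)<0$. The arrow from $s_1=AC$ to $j$ is surjective, so we must compute $a^2z_{s_1}=w_az_{s_1}$. By the pushing rule at $c_1$, this is zero unless $h(v_1),\dots,h(v_{n-1})\ge0$. In that case the first $n-2$ letters transport it to $s_{n-1}$. If $h(c_2)\ge0$, the last letter is an arrow to $s_n$. If not, we are in the original situation with $c_1,c_2$ in place of $c_0,c_1$. This recursion stops, because $\gamma$ is not asymptotic to the wall. It gives the stated formula, and so $\dim M(\gamma,U)\le\dim\tilde U$.

It remains to check that the formulas make $N=\bigoplus_j\tilde U_j$ a $\Lambda$-module, since $N$ is then a quotient of $M(\gamma,U)$.

*Both letters kill every bottom $s_n$.* Going forward, $h$ is negative at all vertices beyond $c$ on the ray through $v_{n+1}$. So there is neither an arrow nor a detour. Going backward, the reversed function $-h$ is negative at both $v_{n-1}$ and $v_{n-2}$, with the same conclusion.

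*Alternating words of length $n$ act as zero.* A letter that does not act by an arrow has image in a bottom or acts as zero. A sequence of $n-1$ alternately labelled arrows also ends in a bottom.

*We have $a^2=w_a$ on each $\tilde U_j$.* There are three cases.

- If $h(C)<0$, then $\tilde U_j\subseteq aN$, and both sides vanish by the two preceding statements.
- If $h(C)\ge0$ and $h(A)=0$, then $j$ is the source of a cell, and both paths in the cell are identities.
- If $h(C)\ge0$ and $h(A)>0$, enter the same triangle through $BC$. Then $j$ plays the role of $s_1$ in the recursion above. That recursion is valid in $N$, because bottoms are killed. It identifies $w_a|_{\tilde U_j}$ with the arrow to $BC$ followed by $a$.

Finally, $a^2N=w_aN$ lies in the sum of the bottoms, so $ba^2=0$ for both letters $b$. For $b\ne a$ the word $a^2b=w_ab$ ends in $ab^2$, so it is zero too. Thus all words of length $n$ vanish. ∎

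**Proposition 5.2.** *The unit $\tilde U\to\operatorname{res}_\gamma M(\gamma,U)$ splits.*

*Proof.* Put $N=M(\gamma,U)$. A cosection on $N$ consists of one block $\tilde U_{(\gamma,E)}\to\tilde U_{(\delta,E)}$ for each $G$-orbit of triples $(\gamma,\delta,E)$, with both lines in the given orbit. For each arrow $\xi\colon(\delta,AB)\to(\delta,BC)$ it must satisfy
$$\tilde U_\xi\,\varphi_{(\delta,AB)}=\varphi_{(\delta,BC)}\,a\qquad\text{on each }\tilde U_{(\gamma,AB)}. \tag{6}$$

Suppose $a$ acts in (6) by a detour. Then the right side involves the block of the triple $(\gamma,\delta^{c_1\cdots c_q},[c_q,c_{q+1}])$, where the half-turns are applied successively. Each successive image of $\delta$ has $h\ge0$ at the next centre, while $h_\gamma<0$ there. By (3), this triple has no larger $\kappa$ than $(\gamma,\delta,AB)$. It has strictly smaller $\kappa$ if $h_\delta(C)>0$.

Define the block to be the identity if $\gamma=\delta$, and zero if the lines cross. If they are disjoint, enter the triangle for which $\gamma$ lies to the left of $\delta$. Then $h_\gamma\ge0$ implies $h_\delta>0$ on $\mathbb H$.

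- If $h_\delta(C)>0$, the arrow $\xi$ is bijective, because $h_\delta(A)>0$. Define the block by (6).
- If $h_\delta(C)\le0$, both lines have an arrow from $AC$ to $AB$. The arrow of $\gamma$ is bijective, because $h_\gamma(B)$ and $h_\gamma(C)$ are negative. Define the block by the equation for the arrow of $\delta$, restricted to $\tilde U_{(\gamma,AC)}$.

Each definition refers only to a block with smaller $\kappa$, or to the same two lines one edge further on. So the recursion terminates.

We now check (6). It is clear for equal lines, and both sides vanish for crossing lines. If $\delta$ lies to the left of $\gamma$, it is the definition of the block at $(\gamma,\delta,BC)$. If $\gamma$ lies to the left of $\delta$ and $h_\delta(C)>0$, it is the definition of the block at $(\gamma,\delta,AB)$. In particular, (6) holds on all of $N$ for every arrow with $h_\delta(C)>0$.

In the remaining case $h_\delta(C)=0>h_\gamma(C)$. Then $\xi$ is the projection $E_0\to s_n$ of a cell, and $\tilde U_{(\gamma,AB)}\subseteq aN$. The equations for the other arrows of the cell give
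$$e\varphi_{E_0}a=\varphi_{s_1}=\varphi_{s_n}w_a=\varphi_{s_n}a^2 .$$
So (6) holds on $aN$. ∎

**Proposition 5.3.** *If $(\gamma,U)$ occurs in $M$, then $M(\gamma,U)$ is a summand of $M$. The modules in Theorem 2.2(1) are indecomposable and pairwise non-isomorphic.*

*Proof.* The section and cosection give maps
$$\operatorname{ind}^L_\gamma\tilde U\longrightarrow M\longrightarrow\operatorname{ind}^R_\gamma\tilde U .$$
By Proposition 5.1 and duality, both outer terms have dimension $\dim\tilde U$. The pair $(\gamma,U)$ occurs in the image of the composite. By Corollary 4.2 that image has dimension at least $\dim\tilde U$. So the composite is an isomorphism.

Let $U$ be indecomposable. By Proposition 5.2 and Krull–Schmidt, $(\gamma,U)$ occurs in an indecomposable summand of $M(\gamma,U)$. By Corollary 4.2, that summand is the whole module.

Suppose $M(\gamma,U)\cong M(\delta,U')$ for two different entries of the list. Both pairs then occur in this module. If the orbits are equal, then $(\gamma,U\oplus U')$ occurs, again by Krull–Schmidt. In either case Corollary 4.2 gives $\dim\tilde U\ge\dim\tilde U+\dim\tilde U'$, which is absurd. ∎

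## 6. The wall modules

The relations (1) imply
$$Yg_1=Xg_2=y^2g_1=x^2g_2=0,\qquad x^2g_1=y^2g_2\alpha,\qquad y^2g_2=x^2g_1\beta. \tag{7}$$
In particular $x^2g_1(1-\beta\alpha)=0$. So $x^2g_1=0$ is automatic unless $V\cong\Theta_r$. For $\Theta_r$, let $\pi$ denote the constant term of a polynomial in $\theta$.

It follows that $W=W(V;\varepsilon,\varepsilon')$ is spanned by the two chains
$$g_1,\ yg_1,\ xyg_1,\ \dots,\ Xg_1\qquad\text{and}\qquad g_2,\ xg_2,\ yxg_2,\ \dots,\ Yg_2,$$
together with $g_0$ if $\varepsilon=1$, and $g_\infty=x^2g_1(1)$ if $\varepsilon'=1$.

Conversely, take the formal direct sum of these spaces. Let $x$ and $y$ act along the chains, by the defining relations, by $yXg_1=xYg_2=g_\infty\pi$ if $\varepsilon'=1$, and by zero otherwise. Then $a^2$ and $w_a$ agree on $g_0,g_1,g_2$ and vanish on the remaining terms. Words of length $n$ vanish, because $\pi(\theta^{r-1})=0$ when $\varepsilon=\varepsilon'=1$. So the sum is direct in $W$, which proves the dimension formula.

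This description shows that $W^*$ is a wall module with $\varepsilon$ and $\varepsilon'$ interchanged. Hence a homomorphism $M\to W$ is the same as a pair of linear maps $\psi_i\colon M\to V_i$, its coordinates at $Xg_1$ and $Yg_2$, such that
$$\psi_2x=\alpha\psi_1X,\qquad \psi_1y=\beta\psi_2Y, \tag{8}$$
with the following additions. If $\varepsilon=0$ we require $\psi_1y^2=0$, which is automatic unless $V\cong\Theta_r$. If $\varepsilon'=1$ we also specify $\mu\in M^*$ with $\mu y=\pi\psi_1$ and $\mu x=\pi\psi_2$.

Let $\mathcal W(M)$ be the representation (iii) of §3.3. Solutions of (1) in $M$ are morphisms $V\to\mathcal W(M)$. Solutions of (8) are morphisms $\mathcal W(M)\to V$. An endomorphism $F$ of $W$ therefore has a *diagonal* $(\psi_1XFg_1,\ \psi_2YFg_2)\in\operatorname{End}V$.

**Lemma 6.1.** *An endomorphism of $W$ with invertible diagonal is invertible. Hence $W$ is indecomposable.*

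*Proof.* The coordinates at $g_1$ and $g_2$ are $\psi_1X$ and $\psi_2Y$. The coordinate at $g_0$ is detected by $\psi_1y^2=\beta\psi_2x^2$. Apply (7) to $Fg_1$ and $Fg_2$. It shows that, modulo $JW$, each $Fg_i$ is $g_i$ composed with the diagonal. If $\varepsilon=1$, then also $\psi_1y^2Fg_0=\psi_1XFg_1(\theta^{r-1})\ne0$. So $F$ is surjective modulo $JW$, and hence bijective.

Since $\operatorname{End}V$ is local, for every $F$ one of $F$ and $1-F$ has invertible diagonal. ∎

**Lemma 6.2.** *If $\mathcal W(M)$ has a non-zero good summand, then $M$ has a wall module as a summand.*

*Proof.* Suppose some indecomposable good summand $V$ is not a $\Theta_r$. Then we obtain maps $W(V;0,0)\to M\to W(V;0,0)$, and Lemma 6.1 applies.

Otherwise write $\mathcal W(M)=\mathcal V\oplus\mathcal X$, where $\mathcal V\ne0$ is a sum of $\Theta$'s and $\mathcal X$ has no non-zero good summand. By Lemma 3.2, every composite through $\mathcal X$ between good representations is zero. Regard $\mathcal V$ as a $k[\theta]$-module, and let $r$ be its largest block size.

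For $u\in M$, the pair $(xu,yu)$ is a morphism $\Theta_1\to\mathcal W(M)$. The $\mathcal V$-components of these morphisms form a subspace $T\subseteq\ker\theta$. For $\mu\in M^*$, the pair $(\mu y,\mu x)$ is a morphism $\mathcal W(M)\to\Theta_1$. The restrictions of these to $\mathcal V$ form a subspace $S\subseteq\mathcal V^*$. We have $S(T)=0$, since $x^3=0$.

Choose a basis of $\mathcal V/\ker\theta^{r-1}$ adapted to the images of the two subspaces $\{v:\theta^{r-1}v\in T\}$ and $S^\perp$. Take one basis vector and its dual functional. Lifting the first and extending the second, we get $g\in\mathcal V$ and $\psi\in\mathcal V^*$ with $\psi\theta^{r-1}g=1$ such that:

- either $\theta^{r-1}g\in T$ (put $\varepsilon=1$), or $\psi(T)=0$ (put $\varepsilon=0$);
- either $\psi\theta^{r-1}\in S$ (put $\varepsilon'=1$), or $S(g)=0$ (put $\varepsilon'=0$).

The case $r=\varepsilon=\varepsilon'=1$ cannot arise, because $S(T)=0$. The maps $1\mapsto g$ and $v\mapsto\sum_i\psi(\theta^{r-1-i}v)\theta^i$ are morphisms $\Theta_r\to\mathcal V\to\Theta_r$ with invertible composite.

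If $\varepsilon=1$, choose $u$ such that $(xu,yu)$ has $\mathcal V$-component $\theta^{r-1}g$. The $\Theta_i$ form a tube, so the $\mathcal X$-component lands in preinjective summands. It therefore extends along $\Theta_1\subseteq\Theta_r$. Add this extension to the first morphism. If $\varepsilon'=1$, correct the second morphism dually.

Since composites through $\mathcal X$ vanish, the two morphisms now satisfy all the conditions for homomorphisms $W(\Theta_r;\varepsilon,\varepsilon')\to M\to W(\Theta_r;\varepsilon,\varepsilon')$. The composite has invertible diagonal. ∎

**Lemma 6.3.** *Different wall data give non-isomorphic modules, and no wall module is isomorphic to a module $M(\gamma,U)$.*

*Proof.* We have $\varepsilon'=\dim(x^2W\cap y^2W)$ and $\varepsilon+\varepsilon'=\dim x^2W$. If $\varepsilon+\varepsilon'>0$, then $\dim W$ determines $r$. If $\varepsilon=\varepsilon'=0$, then $\dim XW=\dim V_1$ and $\dim YW=\dim V_2$, so $V$ is the only indecomposable good summand of $\mathcal W(W)$. This proves the first statement.

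Now suppose $W\cong N=M(\gamma,U)$.

*Case $\varepsilon=\varepsilon'=0$.* Then $x^2=y^2=0$ on $N$, so all its cells and detours are zero. Thus $N$ is the string or band module for $k\langle x,y\rangle/(x^2,y^2)$ given by the edges that $\gamma$ crosses. The module $W$ is the string or band module given by the spokes along one side of a wall. By [Ri], such a module determines its word up to inversion and rotation. The word determines the axis up to $G$, so $\gamma$ would be a wall.

*Case $\varepsilon=1$.* Let $\Psi_x$ and $\Psi_y$ be the spaces of functionals factoring through $\psi_1$ and $\psi_2$. By (8),
$$\Psi_xy=\Psi_yY,\qquad \Psi_yx=\Psi_xX,\qquad \Psi_xx^2=\Psi_yy^2=0 .$$
Since $\Psi_xXxg_0\ne0$, there is a position $j$ with $\Psi_xXx\tilde U_j\ne0$. Here $x$ must act by an arrow, say $s_0\to s_1$ at a vertex $c$. Then $h<0$ at all vertices beyond $c$ on the wall of $s_0$.

We have $\Psi_xX\,Z(\gamma,s_1)\ne0$. The pushing rule and $\Psi_xx^2=0$ show that $\gamma$ meets $s_{n-1}$ and that $\Psi_xZ(\gamma,s_{n-1})\ne0$. By (4), $\Psi_yY$ is then non-zero at the first spoke of the next vertex of the wall. Repeating this, with $x$ and $y$ interchanged each time, makes $\gamma$ asymptotic to the wall. That is impossible.

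*Case $\varepsilon'=1$.* This is dual to the previous case, since $\operatorname{ind}^L_\gamma\tilde U\cong\operatorname{ind}^R_\gamma\tilde U$ by the proof of Proposition 5.3. ∎

## 7. Every module detects an axis

Fix $M\ne0$. A *gallery* is a sequence of edges $E_i$ in which consecutive edges are two sides of a triangle and consecutive triangles are distinct. It *turns right* at a step if the common vertex of the two edges is on its right, and *turns left* otherwise.

A gallery is *live* if there are $z_i\in M$ and $\varphi_i\in M^*$ with $\varphi_i(z_i)\ne0$ such that, in each triangle of colour $a$,
$$\begin{aligned} z_{i+1}&=az_i,& \varphi_i&=\varphi_{i+1}a&&\text{at a right turn},\\ z_i&=az_{i+1},& \varphi_{i+1}&=\varphi_ia&&\text{at a left turn}.\end{aligned}$$
For any solutions of these equations, $\varphi_i(z_i)$ is independent of $i$. Liveness is preserved by reversal and by $G$.

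A finite gallery has an outer triangle beyond each end edge. Call their apexes $o$ and $o'$. A live gallery is *capped* if its data can be chosen so that each end, with outer colour $a$, is either

- *plain*: $az=0$ and $\varphi a=0$; or
- *notched*: $z\in aM$ and $\varphi\in M^*a$.

The two mixed combinations of these conditions would force $\varphi(z)=0$.

**Lemma 7.1.** *If $k$ is finite, there is a capped gallery, or a periodic bi-infinite live gallery with periodic data.*

*Proof.* Suppose there are arbitrarily long live galleries. In one of them the values of $z_i$, $\varphi_i$ and the colour of the next triangle repeat simultaneously. Repeating the intervening stretch by an element of $G$ gives a periodic gallery.

Otherwise take a longest live gallery $E_0,\dots,E_r$. One exists, since a single edge is live. Let $L$ be the space of last terms of solutions of the $z$-equations with first term zero. By induction on $r$, the last terms of solutions of the $\varphi$-equations form $L^\perp$.

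The extension by a right turn is not live, so $L^\perp\cap M^*a$ kills $z_r$. That is, $z_r\in L+\ker a$. We can therefore arrange $az_r=0$ without changing $z_0$. Do the same at the other end, and dually for $\varphi$. Both ends are then plain. ∎

The triangles are the chambers of a Coxeter complex. We use three standard facts [AB, Chapters 2 and 3].

- A gallery is minimal exactly when it crosses no wall twice.
- Minimal galleries with the same ends are related by moves that replace $n$ consecutive spokes at a vertex by the other $n$.
- The $2n$ triangles at a vertex form a convex set of chambers.

The *ladder* on one side of a wall $H$ consists of the triangles on that side with a vertex on $H$. It crosses $n-1$ spokes at each vertex of $H$, all on different walls. So it is minimal and admits no move. It is therefore the only minimal gallery between any two of its triangles.

**Lemma 7.2.**

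(a) *Suppose a live gallery follows the ladder of $H$, and that each end is either an edge of $H$ or a cap whose outer triangle has a side on $H$. Then both ends are plain caps.*

(b) *A live gallery crosses no wall twice. A capped gallery crosses no wall through $o$ or $o'$.*

*Proof.* (a) Suppose not, and start from an end that is not a plain cap. By duality assume $H$ is on the right. At each vertex of $H$, number the spokes so that $s_0,s_n\subset H$ and the ladder crosses $s_1,\dots,s_{n-1}$.

For $u\in M$, place at $s_i$ the result of applying to $u$ the $i$ colours between $s_0$ and $s_i$. This solves the $z$-equations, because in passing from one vertex to the next we have $w_bu=b(bu)$. We can choose $u$ so that this solution agrees with $z$ on the first edge. On the last edge its value is zero, or is $b^2u$ with $b$ the outer colour. Either kind of cap kills $b^2u$. So the pairing is zero, a contradiction.

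(b) A shortest subgallery with two edges on the same wall follows the ladder of that wall between them. This contradicts (a).

Now suppose a capped gallery crosses a wall $H$ through $o$. Up to that crossing it is minimal and joins two triangles of the ladder, so it follows the ladder. Its first outer triangle then has a side on $H$. This again contradicts (a). ∎

Assume $k$ is finite. Choose a **shortest capped gallery** if there is one, and a periodic live gallery otherwise. We attach to it an oriented axis $\gamma$ and a curve.

In the periodic case the period has infinite order, by Lemma 7.2(b). Since $G$ is cocompact, the period is hyperbolic. Let $\gamma$ be its axis, and let the curve join the midpoints of the edges.

In the capped case the wall of $E_0$ strictly separates $o$ from $o'$. Let $\gamma$ be the line through them, which is the axis of $\sigma_o\sigma_{o'}$. Let the curve run from $o$ through the midpoints to $o'$, and extend it by the two outer rays of $\gamma$. By Lemma 7.2(b), the gallery stays in a single sector at $o$ and in a single sector at $o'$. So it does not meet these rays elsewhere.

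In both cases the curve is simple and proper, and lies within bounded distance of $\gamma$. It has a left side and a right side.

**Lemma 7.3.** *Every vertex with $h_\gamma>0$ lies to the left of the curve, and every vertex with $h_\gamma<0$ lies to the right.*

*Proof.* By reversal it suffices to prove the first statement. Suppose it fails. There are finitely many offending vertices, up to the period if there is one. Choose one, $c$, with $h(c)$ maximal. By (2),
$$h(v)+h(\sigma_cv)>2h(c)\qquad\text{for every vertex }v\ne c. \tag{9}$$

So of any two opposite neighbours of $c$, one lies to the left of the curve. The gallery therefore crosses each of the $n$ walls through $c$ at a spoke of $c$. By minimality and convexity these crossings are consecutive, say $s_1,\dots,s_n$. By Lemma 7.2(b), the gallery does not end at $s_1$ or $s_n$, and does not cross $s_0$ or $s_{n+1}$. So it contains
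$$E^-=[v_0,v_1],\quad s_1,\dots,s_n,\quad E^+=\sigma_cE^- .$$

Let $a$ be the colour of the triangle $cv_0v_1$. Then $z_{E^-}=az_{s_1}$ and $\varphi_{E^+}=\varphi_{s_n}a$, so
$$\varphi_{E^+}(z_{E^-})=\varphi_{s_n}(w_az_{s_1})\ne0 .$$

Consider two galleries starting at $E^+$. The first is the backward tail from $E^-$, rotated by $\sigma_c$ and carrying its vectors $z$. The second is the forward tail, carrying its functionals $\varphi$. Their common initial part is live, and is notched at $E^+$. This common part is finite. Otherwise $\gamma$ and $\sigma_c\gamma$ would share an endpoint, forcing $c\in\gamma$. Let $v$ be the apex of the triangle following it, and note that $v\neq c$.

Suppose the first tail turns left or ends there, and the second turns right or ends. Then the common part is capped at this end too, since mixed conditions would give pairing zero. This contradicts the choice of gallery.

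Otherwise the first tail turns right or ends, and the second turns left or ends. Then each of $v$ and $\sigma_cv$ either lies to the right of the curve or equals $o$ or $o'$. Both therefore have $h\le h(c)$, contradicting (9). ∎

**Proposition 7.4.** *Let $k$ be any field and $M\ne0$. For some axis, the representation attached to $M$ in §3.3 has a non-zero good summand.*

*Proof.* First let $k$ be finite, and use the gallery chosen above. By Lemma 3.2 it suffices to find a non-zero morphism between good representations that factors through the representation attached to $M$.

*Suppose $\gamma$ contains no vertex.* By Lemma 7.3 the gallery is the sequence of edges crossed by $\gamma$. If the period of the data covers $K_\gamma$ exactly $l$ times, the data define a section and a cosection with coefficients $k[t]/(t^l-1)$. The composite has the non-zero matrix entries $\varphi_i(z_i)$.

*Suppose $\gamma$ is a trajectory through vertices.* By Lemma 7.3 the gallery consists of copies of the zigzag. Consecutive copies are separated by $n$ spokes on one side of a vertex of $\gamma$. Let $U$ have one basis vector for each copy, taking one period in the periodic case.

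At a separating vertex, the relation $w_a=a^2$ shows that the two adjacent end vectors can be named $z'$ and $z''$ so that $z'\in aM$ and $z''-z'\in\ker a$. Let the corresponding idempotent, $e$ or $f$, send both basis vectors to the one belonging to $z'$. At a plain cap let it act as $0$, and at a notched cap as $1$. The vectors $z_i$ then define a morphism from the good representation $U$. Dually, the $\varphi_i$ define a morphism to a good representation. The composite again has the non-zero entries $\varphi_i(z_i)$.

*Suppose $\gamma$ is a wall.* The gallery does not cross it, by Lemma 7.2(b). By Lemma 7.3 every edge of the gallery has an endpoint on it, so the gallery follows the ladder. Any caps are plain, by Lemma 7.2(a).

Orient the gallery with the wall on its right. Give $V$ one basis vector for each run $s_1,\dots,s_{n-1}$, again taking one period in the periodic case. Put this vector in $V_1$ if the run is labelled $X$, and in $V_2$ if it is labelled $Y$. Let $\alpha$ and $\beta$ send each run to its predecessor, or to zero if it has none. The vectors $z_{s_1}$ satisfy (1). Dually, the functionals $\varphi_{s_{n-1}}$ satisfy (8). The composite is non-zero as before.

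This proves the proposition over finite fields, and hence over each $\overline{\mathbb F}_p$.

Now fix $d=\dim M$. By Lemma 3.3 and Corollary 4.2, a trajectory that gives a good summand has a cycle or zigzag with at most $d$ positions. There are finitely many such orbits. So the assertion for dimension $d$ is a first-order sentence about the field. By the Lefschetz principle it holds over every algebraically closed field.

For arbitrary $k$, a good summand therefore exists after a finite field extension. Restricting scalars gives a non-zero good summand of a finite direct sum of copies of the original representation. Krull–Schmidt finishes the proof. ∎

**Proof of Theorem 2.2.** The dimensions were computed in Proposition 5.1 and §6. The listed modules are indecomposable and pairwise non-isomorphic by Proposition 5.3 and Lemmas 6.1 and 6.3.

Let $M$ be indecomposable, and take the axis provided by Proposition 7.4. If it is a trajectory, then $M$ has a non-zero summand $M(\gamma,U)$, by Lemma 3.3 and Proposition 5.3, and we may take $U$ indecomposable. If it is a wall, then $M$ has a wall module as a summand, by Lemma 6.2. In either case $M$ is that summand. ∎
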